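\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{rem}{Remark}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\done}{\hfill$\Box$\medskip}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}

\title{The cohomology ring of a Hamiltonian fibration\\
with symplectically aspherical fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Hamiltonian fibration with symplectically aspherical fiber
has the cohomology ring of a product, over any finite complex and with
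coefficients in any field. The same holds over the integers, with degrees
read modulo twice the minimal Chern number. We then obtain an additive
splitting over the integers for fibers without holomorphic spheres, over
any closed symplectic base.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension
$2n$. A bundle $P\to B$ with fiber $M$ is Hamiltonian if its structure
group is $\Ham(M,\omega)$. Lalonde and McDuff [LM] conjectured that the
rational cohomology of $P$ is additively that of $B\times M$. This holds
when $M$ has the hard Lefschetz property [Bl], when $B=S^2$ ([LMP], [Mc],
following [Se]), and over several other bases [LM].

Our subject is the finer problem in which torsion and cup products are
kept. Here splitting fails already for $M=S^2$, so one must restrict either
the base or the fiber. Most of the earlier work restricts the base.
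Abouzaid, McLean and Smith [AMS] proved additive splitting over $\ZZ$ for
$B=S^2$ (cf.\ also [BX]). Bai, Pomerleano and Xu [BPX] proved it over every
field when $B$ is a stably rational projective manifold. For cup products,
Seidel observed that the rational cohomology ring splits over $S^2$ if no
fiber contains a holomorphic sphere (cf.\ [Mc], section 1). Over a general
base, K\c{e}dra [Ke] showed that $P$ is homotopically trivial if $M$ is a
$K(\pi,1)$.

Recall that $M$ is symplectically aspherical if $\omega$ vanishes on
$\pi_2(M)$. Such a manifold need not be a $K(\pi,1)$, and $c_1(M)$ need not
vanish on $\pi_2(M)$ [Go]. We show that for these fibers no condition on
the base is needed (Theorem 2.4). For every finite complex $B$ and every
commutative ring $R$, there is an isomorphism of $H^*(B;R)$-algebras
$$H^*(P;R)\cong H^*(B\times M;R).$$
It can be taken to preserve degrees if $R$ is a field or if $c_1(M)$
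vanishes on $\pi_2(M)$. In the remaining cases we only show that it
preserves degrees modulo twice the minimal Chern number, and that the two
sides are isomorphic as graded modules. As a consequence, all the
characteristic classes $\mu_k$ of [Re] and [KM] vanish for such $M$. For
comparison, the first several of them are algebraically independent for a
generic coadjoint orbit [GKT].

The isomorphism comes from the Euler class of one Fredholm section. We
cover $B$ by contractible sets and attach a great circle of $S^2$ to each
of them. Since $\Ham(M,\omega)$ is connected, $P$ can be trivialized
consistently along these circles. We impose a Cauchy--Riemann equation on
maps $S^2\to P_b$ which forces every solution to be constant along the
circles. Its solutions form a correspondence between $P$ and $B\times M$.
Locally on $B$, several solutions can exchange their southern halves, and
this makes the correspondence multiplicative.

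The use of holomorphic sections for such questions is due to Seidel [Se].
The arrangement of circles may be compared with Segal's description of
double loop spaces by planar configurations [Sg]. Treating a degenerating
neck through the Fourier coefficients on its boundary is also a known
device (cf.\ [RRS]).

In the last section we assume only that one compatible almost complex
structure on $M$ has no holomorphic spheres. This allows simply connected
fibers. Using the integral virtual cycles of [BX], we prove additive
splitting over $\ZZ$ for all closed symplectic bases.

\tableofcontents

\section{A criterion for splitting}

This section contains the topology we need. All manifolds in it are
oriented and even dimensional, and their components may have different
dimensions. If $f:N\to Q$ is smooth and proper, $[f]\in H^{\rm even}(Q;\ZZ)$
denotes the class dual to $f$. The fiber product of transverse maps
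represents the cup product of their classes.

Let $P\to B$ be a smooth bundle with fiber $M$, where $B$ and $M$ are
closed and connected. Put
$$X=B\times M,\qquad Y=P\times M,\qquad Q=Y\times_XY.$$
Let $q_1,q_2:Q\to Y$ be the projections and $\Delta:Y\to Q$ the diagonal.
We write $\int$ for integration along the fibers of $Y\to X$ or $Q\to X$,
and we omit obvious pull-backs. For $U\subset B$ open, a class
$\kappa\in H^{\rm even}(Y;\ZZ)$ defines an $H^*(U;R)$-linear map
$$\Theta:H^*(P|_U;R)\to H^*(U\times M;R),\qquad \Theta(a)=\int a\kappa .$$
We say that $\kappa$ is {\em normal} if, for some $b_0\in B$, its
restriction to $P_{b_0}\times M$ is dual to the graph of an orientation
preserving diffeomorphism $\varphi:M\to P_{b_0}$.

\begin{lemma}
Suppose that $\kappa$ is normal and that $U$ has a finite good cover. Then
$\Theta$ and its component of degree zero are isomorphisms. If in addition
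\begin{equation}
\int\kappa=1,\qquad \Delta_!\kappa=q_1^*\kappa\cdot q_2^*\kappa ,
\end{equation}
then $\Theta$ is a ring isomorphism.
\end{lemma}

\pf The maps $\Theta_b:H^*(P_b;R)\to H^*(M;R)$ form a morphism of local
systems on $B$, and $\Theta_{b_0}=\varphi^*$. So every $\Theta_b$ is a
graded isomorphism. This proves the first claim for contractible $U$.
Fiber integration commutes with the Mayer--Vietoris sequences, so the
general case follows from the five lemma. If (1) holds, then
$\Theta(1)=1$ and
$$\Theta(aa')=\int q_1^*a\cdot q_2^*a'\cdot\Delta_!\kappa
=\int q_1^*(a\kappa)\cdot q_2^*(a'\kappa)=\Theta(a)\Theta(a').$$
\done

\begin{lemma}
Assume all the hypotheses of Lemma 1.1. Let $U$ be connected and let $R$ be
a field. Then there is a graded isomorphism of $H^*(U;R)$-algebras which
induces the same map on the fiber as $\Theta$.
\end{lemma}

\pf It is enough to treat a prime field. The algebra $A=H^*(U\times M;R)$
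has two gradings, its own and the one transported by $\Theta$. They agree
on the subalgebra $H^*(U)$ and on the quotient $A/H^{>0}(U)A=H^*(M)$.

Let $G$ be the algebraic group of pairs $(\lambda,g)$, where
$\lambda\in\mathbb G_m$ and $g$ is an algebra automorphism of $A$ which acts
by $\lambda^{\deg}$ on that subalgebra and on that quotient. If
$\lambda=1$, then $g$ acts trivially on the successive quotients of the
filtration $H^{\ge j}(U)A$, so it is unipotent. As $R$ is perfect,
$G^0_{\rm red}$ is a smooth connected solvable group. The two gradings give
two sections $\mathbb G_m\to G^0_{\rm red}$ of $\lambda$, and their images
are maximal tori. By [Bo], Theorem 19.2, they are conjugate by an $R$-point
$(\lambda,g)$. Multiplying by a point of one torus, we may take
$\lambda=1$. Then $g\circ\Theta$ or $g^{-1}\circ\Theta$ is the required map.
\done

The next lemma allows us to check (1) locally.

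\begin{lemma}
Let $f,g:N\to Q$ be smooth maps between closed manifolds. Suppose that $Q$
is covered by open sets $Q_i$ for which there are orientation preserving
diffeomorphisms $S_i:g^{-1}(Q_i)\to f^{-1}(Q_i)$ with $f\circ S_i=g$. Then
$[f]=[g]$.
\end{lemma}

\pf We may treat each dimension of $N$ separately. Put $c=\dim Q-\dim N$
and $A=f(N)\cup g(N)$. For $U$ open in $Q$, write
$H^j_A(U)=H^j(U,U\setminus A;\ZZ)$. Both classes have canonical lifts to
$H^c_A(Q)$. By hypothesis, these lifts agree in each $H^c_A(Q_i)$.

A disc of dimension less than $c$ can be moved off $A$ by general position.
Hence $H^j_A(U)=0$ for $j<c$ and every $U$. The Mayer--Vietoris sequence
then shows that $H^c_A(U\cup U')\to H^c_A(U)\oplus H^c_A(U')$ is injective.
Induction over a finite subcover shows that the two lifts are equal.
\done

Note that no compatibility between the different $S_i$ is required.

\section{Cohomology of Hamiltonian fibrations}

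In this section and the next, $M$ is symplectically aspherical. Until
Theorem 2.4, $P\to B$ is a smooth Hamiltonian fibration over a closed
connected oriented manifold of even dimension. A {\em frame} of $P_b$ is a
symplectomorphism $M\to P_b$ belonging to the Hamiltonian structure.

Triangulate $B$ and number the vertices $1,2,\ldots$. Let $b_0$ be the
vertex $1$, and let $O_i$ be the open star of the vertex $i$. For a simplex
$I$, let $W_I$ be the open star of its barycenter in the barycentric
subdivision. Then $W_I\subset O_i$ for $i\in I$, and $W_I$ meets $W_{I'}$
only if one of $I,I'$ contains the other. Choose smooth functions
$\rho_I,\tau_I,\sigma_I:B\to[0,1]$, supported in $W_I$, such that
$$\sum_I\rho_I=1,\qquad \tau_I=1\ \hbox{near}\ \supp\rho_I,\qquad
\sigma_I=1\ \hbox{near}\ \supp\tau_I .$$
We call $I$ {\em active} at $b$ if $b\in\supp\sigma_I$. The simplices
active at $b$ form a nonempty chain. Therefore $B$ is covered by the open
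sets
$$U_i=\{b\mid \hbox{every simplex active at $b$ contains $i$}\}.$$
We also put $B_i=\bigcup_{I\ni i}\supp\sigma_I$, a compact subset of $O_i$.

For each vertex choose a great circle $\Gamma_i\subset S^2$. We require that
they be distinct, that no three have a common point, and that none contain
the poles $z_\pm$. So $\Gamma_i$ bounds two hemispheres $S_i^\pm\ni z_\pm$.
Write $\Gamma_I=\bigcup_{i\in I}\Gamma_i$. A superscript $\epsilon$ denotes
the open $\epsilon$-neighborhood.

\begin{lemma}
For small $\epsilon$, there is a smooth family of frames
$\Phi_{b,z}:M\to P_b$ defined for $(b,z)$ near
$$Z=\bigcup_iB_i\times\overline{\Gamma_i^\epsilon}.$$
For $b$ near $b_0$, it is a frame $\varphi_1(b)$ independent of $z$.
\end{lemma}

\pf Choose frames $\varphi_i$ over the contractible sets $O_i$, and compact
neighborhoods $B_i'\subset O_i$ of $B_i$. For $i<j$, write
$\varphi_i=\varphi_jg_{ij}$ on $O_i\cap O_j$. This set is empty or
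contractible, and $\Ham(M,\omega)$ is connected. So there is a smooth
homotopy $g_{ij}^s$, $0\le s\le1$, from the identity to $g_{ij}$.

Take cut-off functions $\chi_{ij}$, supported in $O_i\cap O_j$ and equal to
$1$ on $B_i'\cap B_j'$. Take cut-off functions $\beta_{ij}$ on $S^2$, with
pairwise disjoint supports and equal to $1$ near $\Gamma_i\cap\Gamma_j$. On
$B_j'\times\Gamma_j^{2\epsilon}$ put
$$\Phi^j_{b,z}=\varphi_j(b)\prod_{i<j}g_{ij}^{\chi_{ij}(b)\beta_{ij}(z)}(b).$$
At most one factor of the product differs from the identity. If $\epsilon$
is small, $\beta_{ij}=1$ on $\Gamma_i^{2\epsilon}\cap\Gamma_j^{2\epsilon}$.
Thus $\Phi^j=\varphi_i=\Phi^i$ on the common domain when $i<j$, and the
$\Phi^j$ fit together. Near $b_0$ only $\Phi^1=\varphi_1$ occurs.
\done

We call the components of $S^2\setminus\bigcup_i\Gamma_i$ {\em regions}.
Taking $\epsilon$ smaller, choose an open disc in each region whose closure
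misses all the $\overline{\Gamma_i^\epsilon}$. Let $\Omega$ be the union of
these discs.

Each component of $S^2\setminus\Gamma_I$ is an open disc. By descending
induction on $\dim I$, choose in it a closed disc with real analytic
boundary. We make its interior contain all points of the component outside
$\Gamma_I^\epsilon$, and all discs already chosen in the component for
simplices containing $I$. Removing the interiors of these discs from $S^2$
leaves a connected planar surface $\Sigma_I$, and
$$\Gamma_I\subset{\rm int}\,\Sigma_I,\qquad
\Sigma_I\subset\Gamma_I^\epsilon,\qquad
\Sigma_I\subset{\rm int}\,\Sigma_{I'}\quad\hbox{for } I\subsetneq I'.$$
Around each boundary circle $\gamma$ of $\Sigma_I$ choose a thin conformal
cylinder $A_\gamma\subset\Gamma_I^\epsilon\setminus\Gamma_I$. We take them so
thin that the cylinders belonging to any chain of simplices are disjoint.

Fix a large number $L$. Let $j_b$ be the complex structure on $S^2$ obtained
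by stretching the axial coordinate in the middle of each $A_\gamma$,
$\gamma\subset\partial\Sigma_I$, so that its length grows by
$2L\sigma_I(b)$. It depends smoothly on $b$. When $\sigma_I(b)=1$,
$A_\gamma$ contains a standard cylinder $[-L,L]\times S^1$. Its coordinates
$(s,\theta)$ do not depend on $b$, and $s$ increases away from $\Gamma_I$.
In this case we call $C_\gamma=[-1,1]\times S^1$ the {\em core} of
$A_\gamma$. We denote by $\Sigma_I(c)$ the surface containing $\Gamma_I$
which is bounded by the circles $s=c$.

Next we choose the data on the target. Fix a compatible almost complex
structure on $M$, so that each $T_pM$ is a Hermitian space. For small $r$,
there is a smooth family of Darboux charts
$e_p:\{\xi\in T_pM\mid|\xi|<2r\}\to M$ with $e_p(0)=p$. There is also a
smooth family of compatible structures $J^p$ on $M$ such that $e_p$ is
$J^p$-holomorphic on $|\xi|\le r$. For $x=(b,p)\in X$, choose smoothly:

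\medskip\noindent
(i) a $1$-form $H_b$ on $S^2$ with values in $C^\infty(P_b)$, whose
Hamiltonian vector field is $X_H=-(d_z\Phi)\Phi^{-1}$ near $Z$;

\noindent
(ii) compatible structures $J_{x,z}$ on $P_b$, equal to
$(\Phi_{b,z})_*J^p$ near $Z$.

\medskip\noindent
For $b$ near $b_0$ we take $H_b=0$ and $J_{x,z}=\varphi_1(b)_*J^p$ for all
$z$. None of these choices involves $L$.

For a map $u:S^2\to P_b$, put $d_Hu=du+X_H(u)$, with the conventions of
[MS], section 8.1. Where $\Phi$ is defined, we always write
$v=\Phi^{-1}u$. Near $Z$, the equation $(d_Hu)^{0,1}=0$ says that $v$ is
$J^p$-holomorphic.

We modify this equation on the cores. Fix a smooth function
$\beta(s)\ge0$, supported in $(-\frac12,\frac12)$, with integral $1$. For
$\xi=\sum_k\xi_k(s)e^{ik\theta}$ and $0\le t\le1$, define
$$K_t\xi=\beta(s)\sum_{k>0}(1-t^k)
\left(e^{k(s-1)}\xi_k(1)e^{ik\theta}
-e^{-k(s+1)}\xi_{-k}(-1)e^{-ik\theta}\right).$$
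This operator is complex linear and smoothing. It depends smoothly on $t$,
and $K_1=0$. We will see that it has the effect of inserting a further
cylinder of length $-\log t$.

Let $\B$ be the Banach manifold of pairs $(x,u)$, where
$u\in W^{1,4}(S^2,P_b)$ satisfies the following open condition: if
$b\in\supp\tau_I$ and $\gamma\subset\partial\Sigma_I$, then
$v|_{C_\gamma}=e_p(\xi_\gamma)$ with $|\xi_\gamma|<r$. All homotopy classes
of $u$ are allowed. Pick one boundary circle $\gamma_I$ of each $\Sigma_I$.
Define a smooth section $\F=(\F_1,\F_2)$ of the bundle with fiber
$L^4(\Lambda^{0,1}\otimes u^*TP_b)\oplus T_pM$ by
\begin{align*}
\F_1(x,u)&=(d_Hu)^{0,1}-\frac12\sum_I\sum_{\gamma\subset\partial\Sigma_I}
K_{1-\tau_I(b)}\xi_\gamma\,(ds-i\,d\theta),\\
\F_2(x,u)&=\sum_I\frac{\rho_I(b)}{2\pi}
\int_0^{2\pi}\xi_{\gamma_I}(1,\theta)\,d\theta .
\end{align*}
The terms of the first sum are read in the chart $\Phi\circ e_p$.

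A {\em perturbation} is a smooth family of $(0,1)$-forms $\nu(x,z,y)$ with
values in $T_yP_b$, where $y\in P_b$. We require that $|\nu|\le1$ and that
the support in $z$ be a compact subset of $\Omega$. Put
$$N(\nu)=\{(x,u)\in\B\mid\F_1(x,u)=\nu(x,\cdot,u),\ \F_2(x,u)=0\}.$$
It has a projection $\pi:N(\nu)\to X$ and evaluation maps
$\ev_\pm:N(\nu)\to Y$, given by $\ev_\pm(x,u)=(u(z_\pm),p)$.

\begin{proposition}
If $L$ is large, the following hold.

\noindent
{\rm(1)} $\F-\nu$ is a canonically oriented Fredholm section, of index
$\dim X+2c_1(u)$ at $(x,u)$. Its zero set is compact, also when $\nu$
varies in a compact family.

\noindent
{\rm(2)} For generic $\nu_1,\ldots,\nu_m$, the spaces $N(\nu_l)$ and their
fiber product over $X$ are cut out transversally.

\noindent
{\rm(3)} There is a transverse $\nu$ such that, over a neighborhood of
$b_0$, $N(\nu)$ consists of the constant maps $u=\varphi_1(b)(p)$, and $\pi$
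preserves orientation there.
\end{proposition}

Now let $\nu_l$ be indexed by $l\in\ZZ/m$. A {\em labeling} is a map
$\alpha$ from the set of regions to $\ZZ/m$. Let $\nu_l^\alpha$ be the
perturbation which equals $\nu_{l+\alpha(C)}$ in each region $C$. The
substitution $(\nu_l)\mapsto(\nu_l^\alpha)$ is invertible, and there are
finitely many labelings. So for generic $(\nu_l)$, Proposition 2.2(2)
applies to every tuple $(\nu_l^\alpha)$. We obtain a closed oriented
manifold
$$\N=\coprod_\alpha N(\nu_1^\alpha)\times_X\cdots\times_XN(\nu_m^\alpha).$$

\begin{proposition}
Let $(\alpha,x,u_1,\ldots,u_m)\in\N$ with $b\in U_i$. Put
$$(\alpha',u_l')=(\alpha,u_l)\ \hbox{on}\ S_i^+,\qquad
(\alpha',u_l')=(\alpha+1,u_{l+1})\ \hbox{on}\ S_i^- .$$
This defines an orientation preserving diffeomorphism of $\N|_{U_i}$ onto
itself.
\end{proposition}

Both propositions are proved in section 3. We first deduce the main result.

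\begin{theorem}
Let $(M,\omega)$ be closed, connected and symplectically aspherical, with
$c_1(\pi_2(M))=d\ZZ$. Let $P\to B$ be a Hamiltonian fibration with fiber $M$
over a connected finite CW complex, and let $R$ be a commutative ring. Then
there is an isomorphism of $H^*(B;R)$-algebras
$$\Theta:H^*(P;R)\to H^*(B\times M;R)$$
which induces the identity on $H^*(M;R)$ and preserves degrees modulo $2d$.
Its component of degree zero is an isomorphism of graded modules. If $d=0$
or if $R$ is a field, $\Theta$ can be chosen graded.
\end{theorem}

\pf Replace $B$ by the double of a regular neighborhood of $B$ in an even
dimensional Euclidean space, and pull $P$ back by the retraction onto $B$.
The group $\Ham(M,\omega)$ is a Lie group by [On], so the bundle may be
taken smooth by [MW]. We will apply Lemmas 1.1 and 1.2 with $U$ the
interior of the regular neighborhood.

For transverse $\nu$, the manifold $N(\nu)$ represents the Euler class of
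the Fredholm section $\F$. This class does not depend on $\nu$, by
Proposition 2.2(1) and homotopy invariance (cf.\ [LT], Theorem 1.1). Put
$$e=[\pi]\in H^*(X;\ZZ),\qquad \kappa_0=[\ev_+]\in H^*(Y;\ZZ).$$
Then $\int\kappa_0=e$. Moving $z_-$ to $z_+$ along a path gives
$$[\ev_-]=\kappa_0,\qquad [(\ev_+,\ev_-)]=\Delta_!\kappa_0 .$$
By Proposition 2.2(3), $\kappa_0$ is normal and $e$ restricts to $1$ over
$b_0$. Since $X$ is connected, $e$ is $1$ plus terms of positive degree,
hence a unit. So $\kappa=\kappa_0e^{-1}$ is normal and $\int\kappa=1$.

Consider the two maps $f,g:\N\to Q$ over $X$ given by
$$f=\big(u_1(z_+),u_1(z_-)\big),\qquad g=\big(u_1(z_+),u_2(z_-)\big).$$
Over $U_i$, $g$ is the composition of $f$ with the diffeomorphism of
Proposition 2.3. So $[f]=[g]$ by Lemma 1.3. If there are $h$ regions, then
$\N$ is the union of $m^h$ transverse fiber products. The equality
therefore reads
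$$m^h\,\Delta_!\kappa_0\cdot e^{m-1}
=m^h\,q_1^*\kappa_0\cdot q_2^*\kappa_0\cdot e^{m-2}.$$
Dividing by $e^m$, we find that $m^h$ annihilates
$\Delta_!\kappa-q_1^*\kappa\cdot q_2^*\kappa$. This holds for $m=2$ and for
$m=3$, so the class is zero. Thus $\kappa$ satisfies (1).

By the index formula, the components of $\kappa$ have degree $2n$ modulo
$2d$. All the assertions now follow from Lemmas 1.1 and 1.2.
\done

Over a simply connected base, the coupling class is the unique class
$c\in H^2(P;\RR)$ which extends $[\omega]$ and for which $c^{n+1}$ has fiber
integral zero. The fiber integrals of $c^{n+k}$ in the universal bundle are
the classes $\mu_k\in H^{2k}(B\Ham(M,\omega);\RR)$ (cf.\ [KM]).

\begin{corollary}
If $M$ is symplectically aspherical, the universal coupling class satisfies
$c^{n+1}=0$. In particular, $\mu_k=0$ for all $k\ge1$.
\end{corollary}

\pf Real cohomology classes are detected on finite complexes. Since
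$B\Ham(M,\omega)$ is simply connected, it is enough to consider simply
connected finite bases. Take $\Theta$ graded. Then
$\Theta^{-1}(1\otimes[\omega])$ extends $[\omega]$ and its $(n+1)$-st power
is zero. So it is the coupling class.
\done

\begin{rem}
{\rm Some hypothesis on $M$ is necessary. The nontrivial $S^2$-bundle over
$S^2$ does not have the integral cohomology ring of a product. For the
sphere bundle of an oriented rank three vector bundle with $w_3\ne0$,
additive splitting fails modulo $2$.}
\end{rem}

\section{The proof of Propositions 2.2 and 2.3}

We begin by interpreting $K_t$. Let
$$\mathbb A_t=\{(y,w)\in\mathbb C^2\mid yw=te^{-2},\ |y|\le1,\ |w|\le1\}.$$
This is an annulus for $t>0$ and a pair of discs joined at a node for
$t=0$. Embed the parts $s\le-\frac12$ and $s\ge\frac12$ of
$[-1,1]\times S^1$ in $\mathbb A_t$ by $y=e^{-(s+1)-i\theta}$ and
$w=e^{s-1+i\theta}$, respectively.

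\begin{lemma}
Smooth solutions of $(\partial_s+i\partial_\theta)\xi=K_t\xi$ on
$[-1,1]\times S^1$ correspond bijectively to holomorphic functions
$\hat\xi$ on $\mathbb A_t$, smooth up to the boundary, by the rule
$\hat\xi=\xi$ for $|s|\ge\frac12$. Moreover,
$$\sup|\hat\xi|\le\sup_{|s|=1}|\xi|,\qquad \sup|\xi|\le5\sup_{|s|=1}|\xi| .$$
If $t=0$, the value of $\hat\xi$ at the node is the mean of
$\xi(1,\cdot)$.
\end{lemma}

\pf We solve the equation one Fourier mode at a time. It says that $\xi_0$
is constant and that, for $k>0$,
\begin{align*}
\xi_{-k}(s)&=e^{-k(s+1)}\Big(1-(1-t^k)\int_{-1}^s\beta\Big)\xi_{-k}(-1),\\
\xi_k(s)&=e^{k(s-1)}\Big(1-(1-t^k)\int_s^1\beta\Big)\xi_k(1).
\end{align*}
The corresponding function is
$$\hat\xi=\xi_0+\sum_{k>0}\xi_{-k}(-1)y^k+\sum_{k>0}\xi_k(1)w^k,$$
and every holomorphic function on $\mathbb A_t$ has a unique expansion of
this form. The first inequality is the maximum principle. It implies the
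second for $|s|\ge\frac12$. For $|s|\le\frac12$, we have
$|\xi_k(s)|\le e^{-|k|/2}\sup_{|s|=1}|\xi|$, and $\sum_ke^{-|k|/2}<5$.
\done

Let $\hat S_b$ be obtained from $(S^2,j_b)$ by replacing each core
$C_\gamma$, $\gamma\subset\partial\Sigma_I$, with $\mathbb A_{1-\tau_I(b)}$.
It is a connected nodal curve of genus zero. By Lemma 3.1, a point
$(x,u)\in N(\nu)$ determines a solution $\hat u$ of the unmodified equation
on $\hat S_b$. It equals $u$ outside the cores. On the inserted pieces it is
the $J^p$-holomorphic map $\hat v=e_p(\hat\xi_\gamma)$, written in the frame
$\Phi$.

\begin{lemma}
The energy of $\hat u$ is bounded independently of $L$, $\nu$ and $(x,u)$.
If $L$ is large, $\sigma_I(b)=1$ and $\gamma\subset\partial\Sigma_I$, then
$v=e_p(\xi)$ with $|\xi|\le r/2$ on $[-2,2]\times S^1\subset A_\gamma$.
\end{lemma}

\pf Replacing $v$ by $\hat v$ on a core does not change the integral of
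$\omega$, because both maps lie in a Darboux ball and have the same boundary
values. So the energy identity ([MS], section 8.1) gives
$$E(\hat u)=\int|\nu(u)|^2+\int u^*\omega+\int R_H(u),$$
where $R_H$ is the curvature $2$-form of $H$. The middle term vanishes by
asphericity. The other two have bounds which do not involve $L$. Hence
$E(\hat u)\le E_0$ for a constant $E_0$.

Let $I$ be the largest simplex with $\sigma_I(b)=1$. Over $\Sigma_I(L)$, the
map $\hat v$ is defined and $J^p$-holomorphic. By the Cauchy--Schwarz
inequality, each boundary cylinder contains a circle $s=s_\gamma\in[2,L]$
whose image has length $O(L^{-1/2})$. Let $T\subset\hat S_b$ be the
connected surface bounded by these circles which contains $\Gamma_I$.

Fill the short loops by discs of area $O(L^{-1})$. Since $T$ has genus zero
and $M$ is symplectically aspherical, $\hat v|_T$ has area $O(L^{-1})$. By
the monotonicity inequality, $\hat v(T)$ lies within $O(L^{-1/2})$ of the
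loops. The number of loops is bounded and $\hat v(T)$ is connected. So
$\hat v(T)$ has diameter $O(L^{-1/2})$.

The circles which appear in $\F_2$ lie in $T$. The equation $\F_2=0$ says
that $0\in T_pM$ is in the convex hull of the values of $e_p^{-1}v$ on them.
Therefore $\hat v(T)$ is within $O(L^{-1/2})$ of $p$. Apart from the cores,
all the cylinders $[-2,2]\times S^1$ in the statement lie in $T$. The cores
are covered by the second inequality of Lemma 3.1.
\done

Let $D$ be the linearization of $\F-\nu$ in the variable $u$, at a point
$(x,u)\in N(\nu)$. Its first component is a real Cauchy--Riemann operator
plus a complex linear compact operator. Its second component is complex
linear, with values in $T_pM$. So $D$ is Fredholm of index $2c_1(u)$.

Let $D_\lambda$, $0\le\lambda\le1$, be obtained by multiplying the
antilinear part of $D$ by $\lambda$. That part has order zero. It vanishes
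over $Z$ wherever $v$ lies in $e_p(\{|\xi|<r\})$. We orient $\det D$ by
transporting the complex orientation of $\det D_0$.

\begin{lemma}
Let $(x,u)\in N(\nu)$, $b\in U_i$ and $0\le\lambda\le1$.

\noindent
{\rm(a)} $v=p$ on a band around $\Gamma_i$ which is independent of $(x,u)$.
Every term of the sum $\F_2$ vanishes.

\noindent
{\rm(b)} Suppose that $D_\lambda\zeta=(\eta,0)$ with $\eta$ supported in
$\Omega$. Then $\zeta$ vanishes on that band, and every term of the
linearization of $\F_2$ vanishes on $\zeta$.

\noindent
{\rm(c)} The image of $D_\lambda$ and the smooth forms supported in $\Omega$
together span the target of $D_\lambda$.
\end{lemma}

\pf Let $I$ be the largest simplex with $\tau_I(b)=1$. The curve $\hat S_b$
has a node for each boundary circle of $\Sigma_I$. These nodes cut off a
tree of spheres $T_0$ containing $\Gamma_I$. Every component outside $T_0$
has exactly one node and meets $\Omega$.

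The map $\hat v|_{T_0}$ is $J^p$-holomorphic, so it is constant. If
$\rho_{I'}(b)>0$, then $\tau_{I'}(b)=1$ and $I'\subset I$. So the mean of
$\xi_{\gamma_{I'}}(1,\cdot)$ is the value of $e_p^{-1}\hat v$ at a node lying
on $T_0$. All these means are thus equal, and $\F_2=0$ forces them to be
zero. A thin band around $\Gamma_i$ lies in $\Sigma_{\{i\}}$ and misses the
cylinders of all simplices containing $i$. It is therefore contained in
$T_0$. This proves (a).

Lemma 3.1 applies equally to the equation $D_\lambda\zeta=(\eta,a)$ when
$\eta$ vanishes on the cores. It turns the first component into a linear
Cauchy--Riemann equation on $\hat S_b$, with matching values at the nodes.
On $T_0$, this is $\bar\partial\zeta=\eta$ for a function with values in
$T_pM$. In the situation of (b), $\zeta$ is constant on $T_0$, and we
conclude as in (a).

The span in (c) is closed, so it is enough to reach $(\eta,a)$ with $\eta$
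smooth. On each core, solve $\bar\partial\zeta=\eta$. Subtract a holomorphic
function so that $\zeta_k(1)=\zeta_{-k}(-1)=0$ for all $k>0$. Then
$K_t\zeta=0$. After extending $\zeta$ and subtracting $D_\lambda\zeta$, we
may assume that $\eta$ vanishes on the cores, and we pass to $\hat S_b$.

On $T_0$, the equation $\bar\partial\zeta=\eta$ has a solution, unique up to
a constant. We choose the constant so that the second component equals $a$.
On each remaining sphere we must solve the equation modulo forms supported
in $\Omega$, with a prescribed value at the node. An obstruction would be a
pair $(\eta^*,a^*)$, where $\eta^*$ is of class $L^{4/3}$, vanishes on
$\Omega$, and solves the adjoint equation with source $a^*$ concentrated at
the node. By unique continuation $\eta^*=0$, and then $a^*=0$. This proves
(c).
\done

\noindent{\bf Proof of Proposition 2.2:}
The index and the orientation were found above. Consider a sequence of
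solutions. On the cylinders $[-2,2]\times S^1$ of Lemma 3.2, the equation is
linear and $|\xi|\le r/2$. Since $K_t$ is smoothing, all derivatives are
bounded near the cores. Elsewhere, $u$ solves an inhomogeneous
Cauchy--Riemann equation with bounded energy. If its gradient were
unbounded, a nonconstant holomorphic sphere would bubble off, and
asphericity excludes this. So a subsequence converges smoothly. The bound
$|\xi|\le r/2$ shows that the limit lies in $\B$, since $\sigma_I=1$ near
$\supp\tau_I$. This proves (1).

Variations of $\nu$ give arbitrary forms along $u$ supported in $\Omega$. By
Lemma 3.3(c), the universal section in the variables $(u,\nu)$ is transverse
to zero for each fixed $x$. The same is then true for $m$ copies with a
common $x$. So (2) follows from the Sard--Smale theorem.

Take $\nu=0$ over a small neighborhood of $b_0$. There $\hat v$ is
$J^p$-holomorphic on all of $\hat S_b$, so $v=p$. The operator $D$ is complex
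linear. The proof of Lemma 3.3, with $\hat S_b$ in place of $T_0$, shows
that it is invertible. So the section is already transverse there, with the
stated orientation. We perturb it only outside a smaller neighborhood of
$b_0$, and (3) follows.
\done

\noindent{\bf Proof of Proposition 2.3:}
By Lemma 3.3(a), all the $u_l$ equal $\Phi(p)$ on a band around $\Gamma_i$.
So the maps $u_l'$ are smooth. Each core of an active simplex lies in one of
the two hemispheres. Hence $u_l'$ satisfies the first equation, with
perturbation $\nu_l^{\alpha'}$. It satisfies the second because the terms of
$\F_2$ vanish separately.

We obtain a self-map $S$ of $\N|_{U_i}$ over $X$, whose $m$-th power is the
identity. It is the restriction of a smooth map of Banach manifolds, namely
the one which patches $u_l$ to $u_{l+1}$ across the band by a cut-off
function in the chart $\Phi\circ e_p$. Thus $S$ is a diffeomorphism.

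It remains to check the orientation at a given point. Let $D_{l,\lambda}$ be
the operators associated with $u_l$. By Lemma 3.3(c) and the compactness of
$[0,1]$, there are finite dimensional complex spaces
$E_l=E_l^+\oplus E_l^-$ of smooth forms along $u_l$ which are transverse to
$D_{l,\lambda}$ for every $\lambda$. Here $E_l^\pm$ is supported in
$\Omega\cap S_i^\pm$. Put
$$E=\bigoplus_lE_l,\qquad V_\lambda=\bigoplus_lD_{l,\lambda}^{-1}(E_l).$$
At the image point, use $E_l'=E_l^+\oplus E_{l+1}^-$, and define $E'$ and
$V_\lambda'$ in the same way. After enlarging the $E_l^\pm$, these spaces are
transverse as well.

By Lemma 3.3(b), exchanging southern halves gives isomorphisms
$V_\lambda\to V_\lambda'$ which are continuous in $\lambda$. The one for
$\lambda=0$ is complex linear. So the one for $\lambda=1$ preserves the
transported orientations.

Extend the elements of $E_l^\pm$ linearly to perturbations supported in the
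same hemispheres. Enlarge the moduli space near our point by allowing these
to be added to $\nu_l^\alpha$. The enlarged space is submersive over $X$,
with vertical tangent space $V_1$. The manifold $\N$ is the regular zero set
of its projection to $E$. By definition, the orientation of $\N$ is induced
by those of $X$, $V_1$ and $E$. The same description holds at the image
point, and $S$ extends to the enlarged spaces by the same formula. The
extension covers the identity of $X$ and a complex linear isomorphism
$E\to E'$. Its vertical derivative is the above map $V_1\to V_1'$. Hence $S$
preserves orientation.
\done

\section{Fibers without holomorphic spheres}

We now drop asphericity. Bubbles may then appear outside $Z$, and the Euler
class has to be replaced by a virtual cycle ([LT] constructs one over the
rationals). We use the integral version, proposed in [FO] and constructed
in [BX] with the global charts of [AMS].

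The statement we need is the following ([BX], sections 1.1 and 1.3; [BPX],
sections 2.1 and 2.2). Let $V$ be a closed symplectic manifold, $J$ a
compatible almost complex structure, and $A\in H_2(V;\ZZ)$. The space
$\overline{\mathcal M}$ of one-pointed genus zero stable maps in class $A$ is
the zero set of a section of a vector bundle over an orbifold $\mathcal U$.
The evaluation map extends to $\ev:\mathcal U\to V$, and $\mathcal U$ may be
shrunk to any open neighborhood of $\overline{\mathcal M}$. There is a class
$\chi\in H_*(\mathcal U;\ZZ)$ of the virtual dimension such that $\ev_*\chi$
is a symplectic deformation invariant. If no stable map in class $A$ has a
nontrivial automorphism, $\ev_*\chi$ is the image of the ordinary virtual
class.

\begin{theorem}
Suppose that $(M,\omega)$ has a compatible almost complex structure $J_0$
with no nonconstant holomorphic sphere. Let $P\to B$ be a Hamiltonian
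fibration with fiber $M$ over a closed connected symplectic manifold. Then
$H^*(P;R)\cong H^*(B\times M;R)$ as graded $H^*(B;R)$-modules, for every
commutative ring $R$.
\end{theorem}

\pf By Lemma 1.1, it is enough to find a normal class in
$H^{2n}(P\times M;\ZZ)$. Choose $\Phi$, $j_b$, $H$ and $J$ as in section 2,
with $J_0$ in place of every $J^p$. Let $\omega_P$ be a closed extension of
the fiberwise symplectic forms. On $V=P\times S^2$, put
$$\omega_V=\omega_P-dH+C\omega_{S^2}+C'\omega_B .$$
For large $C$, this form is symplectic on each $P_b\times S^2$. It is
compatible there with the almost complex structure whose holomorphic
sections are the solutions of $(d_Hu)^{0,1}=0$ ([MS], sections 8.1 and 8.2).
For large $C'$, it is symplectic on $V$. Extend the almost complex structure
by a compatible one on the $\omega_V$-orthogonal complement of the fibers of
$V\to B$. For large $C'$, we can take that one to be tamed by $\omega_B$. The
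constants $C,C'$ do not depend on $L$.

Let $A=[{\rm pt}\times S^2]$. The virtual dimension is $\dim V$. Scaling $H$
to zero deforms $\omega_V$ to a product form. For a product almost complex
structure, the only stable maps in class $A$ are the spheres
$\{y\}\times S^2$, and they are regular. Hence $\ev_*\chi=[V]$.

For our structure, a stable map in class $A$ has zero $\omega_B$-area, so it
lies in one $P_b\times S^2$. It consists of the graph of a map $u$, together
with bubbles in fibers $P_b\times\{z\}$. By the hypothesis on $J_0$, there is
no bubble with $(b,z)\in Z$.

We claim that if $\sigma_I(b)=1$, the diameter of $v(\Sigma_I(0))$ tends to
zero uniformly as $L\to\infty$. Indeed, $v$ is $J_0$-holomorphic on
$\Sigma_I(L)$, with energy at most $\omega_V(A)$. Along any sequence with
$L\to\infty$, we may assume that $I$ is fixed and that the length of each
inserted cylinder converges or tends to infinity. By Gromov compactness and
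removal of singularities, the images of $\Sigma_I(0)$ then accumulate on a
connected union of $J_0$-holomorphic spheres. Such a union is a point, which
proves the claim.

Embed $M$ in a Euclidean space, and let $m_I$ be the mean of $v$ over the
circle $s=0$ in $A_{\gamma_I}$. For large $L$, the claim shows that
$\sum_I\rho_I(b)m_I$ lies in a tubular neighborhood of $M$. Projecting to $M$
gives a map $p:\overline{\mathcal M}\to M$. It is continuous because no
bubbling occurs over $Z$. For $b$ near $b_0$, all the maps $u$ are constant,
and $p=\varphi_1^{-1}\circ\ev_P$. Here $\ev_P$ is the $P$-component of
$\ev$. After shrinking $\mathcal U$, extend $p$ to $\mathcal U$ so that this
identity still holds over a neighborhood of $b_0$.

Cap $\chi$ with the pull-back of the generator of $H^2(S^2;\ZZ)$, and push
the result forward by $(\ev_P,p)$. Let $\kappa\in H^{2n}(P\times M;\ZZ)$ be
its Poincar\'e dual. Near $b_0$, the map $(\ev_P,p)$ factors through the graph
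of $\varphi_1$. So $\kappa$ is a multiple of the class of that graph there.
The multiple is $1$, because $\ev_*\chi=[V]$. Thus $\kappa$ is normal.
\done

\begin{corollary}
Let $P\to B$ be a smooth morphism of smooth complex projective varieties,
with connected fibers and with $B$ simply connected. If one fiber $M$
contains no rational curve, then $H^*(P;\ZZ)\cong H^*(B\times M;\ZZ)$ as
graded $H^*(B;\ZZ)$-modules.
\end{corollary}

\pf A K\"ahler form on $P$ makes it a symplectic fibration whose fiberwise
symplectic class extends. Since $B$ is simply connected, the fibration is
Hamiltonian by [LM], Theorem 1.1. Take $J_0$ to be the complex structure of
$M$.
\done

\end{document}
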